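# Harish-Chandra theory for parahoric groups, and the character degrees of $\mathrm{GL}_n(\mathfrak o)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Mackey formula for the Crisp–Meir–Onn induction functors of every linear algebraic group over a finite field, and hence of every parahoric subgroup of a reductive $p$-adic group. This proves the Crisp–Meir–Onn conjecture that the representations of the groups $\mathrm{GL}_n(\mathfrak o)$ form a PSH-algebra. A ring-theoretic form of the same reduction proves Onn's conjecture that the irreducible representations of $\mathrm{GL}_n(\mathfrak o/\mathfrak p^\ell)$ have dimensions given by integer polynomials in $q$ of degree at most $\binom n2\ell$. There are no hypotheses on $p$, on $q$ or on the representations.

## 1. Introduction

Let $\mathfrak o$ be a complete discrete valuation ring with maximal ideal $\mathfrak p$ and residue field $\mathbb F_q$ of characteristic $p$. Put $\mathfrak o_\ell=\mathfrak o/\mathfrak p^\ell$. Representations are complex.

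### Two problems and the previous results

For $\ell>1$, ordinary parabolic induction for $\mathrm{GL}_n(\mathfrak o_\ell)$ does not satisfy the Mackey formula. Crisp, Meir and Onn [CMO1], extending work of Dat [Da], replaced it by the image of the standard intertwining operator. They conjectured that these functors make $\bigoplus_nK_0(\operatorname{Rep}\mathrm{GL}_n(\mathfrak o))$ a PSH-algebra in Zelevinsky's sense [CMO3, Conjecture 1.1]. The missing axiom is a Mackey formula, which they describe as wide open in general. It was known:

- for $\ell=1$ [Ze, HL];
- for principal series [CMO2];
- on the subalgebra generated by the strongly cuspidal series, and for certain nilpotent classes with $\ell=2$ [CMO3].

Outside type $A$, the Mackey formula was known for the Siegel Levi subgroup of $\mathrm{Sp}_4(\mathfrak o_2)$ [CMO1]. The recent formulas for Lusztig induction do not cover this problem. They concern depth zero [Co], deep level Deligne–Lusztig induction from tori [Ch, LNY], or generic representations [Ch, Yu].

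The second problem is due to Onn [On, §1.2]. He conjectured that the dimensions of the primitive irreducible representations of $\mathrm{GL}_n(\mathfrak o_\ell)$ are polynomials in $\mathbb Z[q]$ of degree at most $\binom n2\ell$. Dimensions were known for $\ell=1$ [Gr], for $n=2$ [On], for $n=3$ with restrictions on $p$ [AKOV], for $\ell=2$ and $n\le4$ [Si], and for special families such as regular representations [SS].

### Results

Let $\mathbf G$ be a smooth affine algebraic group over $\mathbb F_q$, not necessarily reductive or connected. Italic letters denote rational points, so $G=\mathbf G(\mathbb F_q)$. Cocharacters are always defined over $\mathbb F_q$. For a cocharacter $\lambda$, let $\mathbf L_\lambda$ be its centralizer, and put
$$\mathbf U_\lambda=\{g:\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}=1\},\qquad \mathbf P_\lambda=\mathbf L_\lambda\mathbf U_\lambda .$$
Let $e_\lambda\in\mathbb C[G]$ be the averaging idempotent of $U_\lambda$. The functors of [CMO1] between representations of $L_\lambda$ and of $G$ are
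$$i^G_\lambda\sigma=\mathbb C[G]e_\lambda e_{-\lambda}\otimes_{\mathbb C[L_\lambda]}\sigma,\qquad r^G_\lambda\pi=e_\lambda e_{-\lambda}\pi .$$

**Theorem A.** *Let $\lambda,\mu$ be cocharacters with centralizers $\mathbf L,\mathbf M$, and let $\Sigma=\{g\in G:{}^g\lambda\text{ commutes with }\mu\}$. For every representation $\sigma$ of $L$,*
$$r^G_\mu\, i^G_\lambda\sigma\;\cong\bigoplus_{g\in M\backslash\Sigma/L} i^M_{{}^g\lambda}\; r_\mu^{{}^gL}({}^g\sigma).$$

Call $\sigma\in\operatorname{Irr}(L)$ *cuspidal* if $r^L_\nu\sigma=0$ for every non-central cocharacter $\nu$ of $\mathbf L$.

**Corollary B.** *Up to isomorphism, $i_\lambda$ and $r_\lambda$ depend only on $\mathbf L_\lambda$. Every irreducible representation of $G$ occurs in $i_\lambda\sigma$ for some cuspidal $\sigma$, and $(\mathbf L_\lambda,\sigma)$ is unique up to $G$-conjugacy.*

**Corollary C.** *The Mackey formula, indexed by Weyl group double cosets, holds for smooth representations of every parahoric subgroup of a reductive group over a non-archimedean local field. The Crisp–Meir–Onn conjecture is true.*

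By Zelevinsky's structure theorem [Ze], the irreducible representations of $\mathrm{GL}_n(\mathfrak o_\ell)$ are therefore parametrized by the partition-valued functions $\rho\mapsto\nu_\rho$ on cuspidal representations $\rho$ of groups $\mathrm{GL}_{n_\rho}(\mathfrak o_\ell)$ with $\sum n_\rho|\nu_\rho|=n$.

**Theorem D.** *Every irreducible representation of $\mathrm{GL}_n(\mathfrak o_\ell)$ has dimension $f(q)$, where*
$$f(t)=t^a\,\frac{(t-1)(t^2-1)\cdots(t^n-1)}{\prod_j\prod_{h}(t^{d_jh}-1)}\in\mathbb Z[t],\qquad \deg f\le\binom n2\ell .$$
*Here $a\ge0$, $d_j\geq1$, the $\nu_j$ are partitions with $\sum_jd_j|\nu_j|\le n$, and $h$ runs over the hook lengths of $\nu_j$.*

These polynomials form a finite set depending only on $n$ and $\ell$, so Onn's dimension conjecture holds. We do not address his separate conjecture on the number of representations of each dimension.

### Method

Our starting point is Yu's computation of scalar products for parahoric induction from Levi subgroups [Yu], which builds on [Lu, Ch]. He cuts the group into deep level Bruhat cells $PK_wwP$. An element $z\neq1$ of $K_w$ contributes nothing, because a generic character is nontrivial on suitable commutators $[\xi,z]$. What remains is confined to the stabilizer of the character.

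Our new point is that genericity need not be assumed. A suitable form of it can always be reached by passing to stabilizers, once non-reductive and disconnected groups are allowed. The commutator argument then applies (§4).

The reduction in §3 is modelled on Boyarchenko's reduction for unipotent groups [Bo]. Section 6 extends the theorems of Isaacs and Halasi on algebra groups [Is2, Ha]. Other borrowed ideas are credited where they occur.

## 2. Cocharacters and Clifford theory

Let $k=\overline{\mathbb F}_q$ and let $F$ be the Frobenius endomorphism. We identify algebraic groups with their $k$-points. Subgroups are reduced and, unless stated otherwise, $F$-stable. We write $[a,b]=aba^{-1}b^{-1}$. The unipotent radical of $\mathbf G^\circ$ is always denoted by $\mathbf N$.

We use the following standard facts [CGP, §2.1 and Theorem C.2.3].

**(G1)** The group $\mathbf U_\lambda$ is connected and unipotent, and $\mathbf L_\lambda$ is connected if $\mathbf G$ is. The product map $\mathbf U_{-\lambda}\times\mathbf L_\lambda\times\mathbf U_\lambda\to\mathbf G$ is an open immersion. The Lie algebras of the factors are the sums of the negative, zero and positive weight spaces. If $\mathbf A$ is a connected unipotent subgroup normalized by $\lambda$, its intersections $\mathbf A^-,\mathbf A^0,\mathbf A^+$ with the factors are connected, and $\mathbf A^-\times\mathbf A^0\times\mathbf A^+\to\mathbf A$ is an isomorphism of varieties.

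**(G2)** If $\mathbf H$ is a connected normal unipotent subgroup, then $\mathbf U_\lambda$ and $\mathbf L_\lambda$ map onto the corresponding subgroups of $\mathbf G/\mathbf H$. (For the components of $\mathbf L_\lambda$, use the conjugacy of maximal tori in $\lambda(\mathbb G_m)\mathbf H$.) By Lang's theorem the same holds for rational points.

**(G3)** Maximal split tori of $\mathbf G$ are conjugate under $G^\circ$.

The functors $i_\lambda$ and $r_\lambda$ are adjoint [CMO1, §2]. So Theorem A is equivalent to the identity
$$\langle i_\lambda\sigma,i_\mu\tau\rangle_G=\sum_{g\in M\backslash\Sigma/L}\big\langle r^{{}^gL}_\mu({}^g\sigma),\,r^M_{{}^g\lambda}\tau\big\rangle_{M\cap{}^gL}\tag{1}$$
for all representations $\sigma$ of $L$ and $\tau$ of $M$.

If $\lambda$ and $\mu$ commute, put $\lambda*\mu=j\lambda+\mu$ with $j\gg0$. An embedding in a general linear group shows that $\mathbf L_{\lambda*\mu}=\mathbf L\cap\mathbf M$ and $\mathbf U_{\lambda*\mu}=(\mathbf L\cap\mathbf U_\mu)\mathbf U_\lambda$. Write $e^L_\mu$ for the idempotent of $L\cap U_\mu$. Since $L$ commutes with $e_{\pm\lambda}$,
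$$e_{\lambda*\mu}=e_\mu^Le_\lambda,\qquad r^G_{\lambda*\mu}=r^L_\mu\, r^G_\lambda.\tag{2}$$

The next lemma is a case of the Clifford theory in [CMO1, §3]. Brackets denote isotypic parts.

**Lemma 2.1.** *Let $\mathbf A$ be a connected normal unipotent subgroup of $\mathbf G$, and let $\psi$ be a linear character of $A$ that is trivial on $A^+$ and $A^-$. Let $\mathbf G'$ be a closed subgroup containing $\lambda$ such that $G'$ is the stabilizer of $\psi$.*

(a) *For every $\pi$, we have $(r^G_\lambda\pi)[\psi|_{A^0}]\cong r_\lambda^{G'}(\pi[\psi])$ as representations of $L\cap G'$.*

(b) *If $G'=G$ and $A^0$ acts on $\sigma$ by $\psi$, then $A$ acts on $i_\lambda\sigma$ by $\psi$.*

*Proof.* Let $\epsilon$ and $\epsilon^0$ be the idempotents of $\psi$ and $\psi|_{A^0}$. Since $A=A^+A^0A^-$,
$$\epsilon^0e_\lambda e_{-\lambda}=e_\lambda e_{-\lambda}\epsilon^0=e_\lambda\,\epsilon\, e_{-\lambda}.$$
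This gives (b), because in that case $\epsilon$ is central.

Let $e'_{\pm\lambda}$ be the idempotents for $\mathbf G'$. Since $\epsilon u\epsilon=0$ for $u\notin G'$, the element $\epsilon e_{\pm\lambda}\epsilon$ is a nonzero multiple of $e'_{\pm\lambda}\epsilon$. Together with $e_{\pm\lambda}=e'_{\pm\lambda}e_{\pm\lambda}$, this shows that $\epsilon e_{-\lambda}\pi=e'_{-\lambda}\pi[\psi]$ and that $e_\lambda$ is injective on $e'_\lambda\pi[\psi]$. So $e_\lambda$ maps $e'_\lambda e'_{-\lambda}\pi[\psi]$ isomorphically onto $e_\lambda\epsilon e_{-\lambda}\pi$. ∎

By (G3), after conjugating $\lambda$ we may always assume that $\lambda$ and $\mu$ lie in one maximal split torus $\mathbf S$. Let $\mathcal N$ be its normalizer in $G$.

**Lemma 2.2.** (a) *We have $\Sigma=M\mathcal NL$ and $G=P_\mu N\mathcal NP_\lambda$.*

(b) *Let $\mathbf H$ be a connected normal unipotent subgroup and let $w,w'\in\mathcal N$. If $w'\in HP_\mu wP_\lambda$, then $w'\in(\mathcal N\cap M)w(\mathcal N\cap L)$.*

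*Proof.* (a) For $g\in\Sigma$, choose a maximal split torus $\mathbf S'$ containing $\mu$ and ${}^g\lambda$. By (G3), $\mathbf S'={}^m\mathbf S$ and ${}^{g^{-1}}\mathbf S'={}^l\mathbf S$ with $m\in M$, $l\in L$. Thus $m^{-1}gl\in\mathcal N$. The reverse inclusion is clear.

Next, (G3) gives $G=G^\circ\mathcal N$. For $w\in\mathcal N$, the Bruhat decomposition of $\mathbf G^\circ/\mathbf N$ gives $G^\circ\subset P_\mu N\mathcal NP_{{}^w\lambda}$. Here the parabolic subgroups lift by (G2), and the normalizer lifts by (G3) for $\mathbf{SN}$. Now multiply on the right by $w$.

(b) Replacing $\lambda$ by ${}^w\lambda$, we may assume $w=1$. Write $w'=ab$ with $a\in HP_\mu$ and $b\in P_\lambda$. Then $\mathbf S$ and ${}^b\mathbf S={}^{a^{-1}}\mathbf S$ are maximal split tori of $\mathbf{HP}_\mu\cap\mathbf P_\lambda$. By (G3) we can change the factorization so that $a,b\in\mathcal N$. The cocharacters ${}^a\mu$ and $\mu$ of $\mathbf S$ agree modulo the unipotent group $\mathbf{HU}_\mu$, so they are equal. Thus $a\in M$, and likewise $b\in L$. ∎

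## 3. Reduction to generic pairs

We need the stabilizers of characters to be algebraic groups. We therefore work with geometric versions of characters.

For a variety $X$ over $k$ put $H^1(X)=H^1_{\text{ét}}(X,\mathbb Q_p/\mathbb Z_p)$. For a connected unipotent group $\mathbf A$, let $\mathbf A^\vee$ be the group of classes $y\in H^1(\mathbf A)$ whose pullback under multiplication is $\mathrm{pr}_1^*y+\mathrm{pr}_2^*y$. For a morphism $f:X\to\mathbf A$ we write $y(f)=f^*y$. Thus $y(ff')=y(f)+y(f')$, and $y(f)=0$ if $f$ is constant.

Fix an embedding $\mathbb Q_p/\mathbb Z_p\subset\mathbb C^\times$. The following facts are standard (see [Se, Ch. VI–VII] and [Bo]).

**(M1)** If $\mathbf H$ is connected and normal in $\mathbf A$, then $\mathbf A\to\mathbf A/\mathbf H$ has a section as a map of varieties. Hence $0\to(\mathbf A/\mathbf H)^\vee\to\mathbf A^\vee\to\mathbf H^\vee$ is exact.

**(M2)** An $F$-fixed $y\in\mathbf A^\vee$ descends uniquely to a class over $\mathbb F_q$ that is trivial at $1$. Its values on Frobenius elements form a linear character $\chi_y$ of $A$, functorially in $\mathbf A$. If $\mathbf A$ is commutative, $y\mapsto\chi_y$ is an isomorphism $(\mathbf A^\vee)^F\to\operatorname{Hom}(A,\mathbb C^\times)$.

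**(M3)** Artin–Schreier theory identifies $(\mathbb G_a^d)^\vee$ with the space $k^d$ of linear forms. On it $F^*$ acts by $c\mapsto c^{1/q}$.

**Lemma 3.1.** *Let $X,X'$ be smooth connected varieties and let $\xi\in H^1(X\times X')$. The set of $a\in X$ with $\xi|_{a\times X'}=0$ is constructible. If it is all of $X$, and $\xi$ vanishes on some $X\times b$, then $\xi=0$.*

*Proof.* Represent $\xi$ by a $\mathbb Z/p^m$-torsor. It is trivial on a geometric fibre exactly when it has $p^m$ connected components there. This is a constructible condition [EGA, §9.7]. If it holds at all closed points, it holds at the geometric generic point. Then the restriction of $\xi$ to $X'_{k(X)}$ comes from $\operatorname{Spec}k(X)$, and it is zero because it vanishes along $b$. Finally, a class on a normal variety that vanishes at the generic point is zero. ∎

**Lemma 3.2.** *Let $\mathbf A$ be a connected normal unipotent subgroup of $\mathbf G$ and let $y\in(\mathbf A^\vee)^F$.*

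(a) *The stabilizer $\mathbf G_y$ is closed and $F$-stable, and it contains $\mathbf A$. On $\mathbf G_y^\circ\times\mathbf A$ we have $y({}^ga)=y(a)$.*

(b) *A cocharacter $\lambda$ lies in $\mathbf G_y$ if and only if $y$ vanishes on $\mathbf A^+$ and $\mathbf A^-$.*

*Proof.* (a) Apply Lemma 3.1 to $y({}^ga)-y(a)$, and recall that a constructible subgroup is closed. Multiplicativity gives $\mathbf A\subset\mathbf G_y$.

(b) The identity $y(a^-a^0a^+)=y(a^-)+y(a^0)+y(a^+)$ gives "if". Conversely, over $k$ the group $\mathbf A^\pm$ has a filtration by connected $\lambda$-stable normal subgroups with quotients $\mathbb G_a$, on which $\lambda$ has nonzero weights. Suppose $y$ is $\lambda$-fixed and vanishes on one term. By (M1), its restriction to the next term is a $\lambda$-fixed element of $\mathbb G_a^\vee$. This is zero by (M3). ∎

A *pair* in $\mathbf G$ is $(\mathbf H,x)$, where $\mathbf H$ is a connected normal unipotent subgroup and $x\in(\mathbf H^\vee)^F$ is fixed by $\mathbf G$. Its character $\chi=\chi_x$ is $G$-invariant. By Lemma 3.2, $\chi$ is trivial on $H\cap U_\lambda$ for every $\lambda$. A representation of a subgroup $\Gamma\subset G$ *lies over $\chi$* if $H\cap\Gamma$ acts on it by $\chi$.

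**Definition.** The pair is *generic* if $\mathbf N/\mathbf H$ is commutative and the radical of the alternating form $\beta(a,b)=\chi([a,b])$ on $N/H$ is fixed pointwise by every cocharacter of $\mathbf G$.

The following extension lemma is due to Boyarchenko [Bo]. We include a proof.

**Lemma 3.3.** *Let $(\mathbf H,x)$ be a pair, and let $\mathbf H\subset\mathbf A\subset\mathbf N$ with $\mathbf B=\mathbf A/\mathbf H\cong\mathbb G_a^d$. If $x([a,a'])=0$ on $\mathbf A\times\mathbf A$, then $x$ extends to an element of $(\mathbf A^\vee)^F$.*

*Proof.* Choose a section $s:\mathbf B\to\mathbf A$ with $s(0)=1$. Put $c(b,b')=s(b)s(b')s(b+b')^{-1}\in\mathbf H$. By Lemma 3.2(a), the class $x(c)\in H^1(\mathbf B^2)$ satisfies the $2$-cocycle identity. It is symmetric by hypothesis. We show that it is a coboundary.

Let $\Lambda_j$ be the perfection of the coordinate ring of $\mathbf B^j$. Artin–Schreier–Witt theory gives
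$$H^1(\mathbf B^j,\mathbb Z/p^m)=\mathbb W_m(\Lambda_j)/(\phi-1),$$
where $\mathbb W_m$ denotes Witt vectors of length $m$ and $\phi$ is their Frobenius. The monomials in the Teichmüller lifts of the coordinates, with exponents in $\mathbb Z[1/p]_{\ge0}$, form a basis of $\mathbb W_m(\Lambda_j)$ over $\mathbb W_m(k)$. The resulting grading by total degree is preserved by pullback along linear maps.

Now $\phi$ maps degree $e$ bijectively to degree $pe$, and $\phi-1$ is surjective in degree $0$. So the sum of the pieces whose degree is a positive integer prime to $p$ maps isomorphically onto $H^1(\mathbf B^j,\mathbb Z/p^m)$, compatibly with linear maps. Therefore $x(c)$ lifts to a symmetric $2$-cocycle in $\mathbb W_m(\Lambda_2)$ for some $m$. After applying a power of $\phi$, this cocycle is a morphism $\mathbf B^2\to\mathbb W_m$.

Every commutative extension of $\mathbb G_a$ by $\mathbb W_m$ is a pullback of $\mathbb W_{m+1}$ [Se, VII §2]. So our cocycle becomes a coboundary after the shift $\mathbb W_m\to\mathbb W_{m+1}$. Thus
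$$x(c(b,b'))=\eta(b)+\eta(b')-\eta(b+b')$$
for some $\eta\in H^1(\mathbf B)$. By Lemma 3.2(a), the class $y(hs(b))=x(h)+\eta(b)$ lies in $\mathbf A^\vee$, and it extends $x$.

The extensions of $x$ form a torsor under $\mathbf B^\vee$, on which $F^*-1$ is surjective by (M3). So one of them is $F$-fixed. ∎

**Proposition 3.4.** *If $(\mathbf H,x)$ is not generic, there is a connected normal unipotent subgroup $\mathbf A\supsetneq\mathbf H$ of $\mathbf G$ such that $\mathbf A/\mathbf H$ is commutative and $x$ extends to an element of $(\mathbf A^\vee)^F$.*

*Proof.* Let $\mathbf C/\mathbf H$ be the identity component of the centre of $\mathbf N/\mathbf H$. For $a\in\mathbf N$, let $\varphi(a)$ be the class $x([a,b])$ in the variable $b\in\mathbf C$. We have
$$[a,bb']=[a,b]\,{}^b[a,b'],\qquad[aa',b]={}^a[a',b]\,[a,b].$$
By Lemma 3.2(a) and (M1), $\varphi$ is therefore a homomorphism $\mathbf N/\mathbf H\to(\mathbf C/\mathbf H)^\vee$. Its kernel $\mathbf K/\mathbf H$ is closed by Lemma 3.1. It is also $F$-stable and normalized by $\mathbf G$.

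Suppose $\mathbf K/\mathbf H$ is finite. By (M2) over $\mathbb F_{q^m}$,
$$q^{m\dim\mathbf N/\mathbf H}\le|\mathbf K/\mathbf H|\,q^{m\dim\mathbf C/\mathbf H}\quad\text{for all }m.$$
So $\mathbf C=\mathbf N$. By (M2) again, the radical of $\beta$ is $K/H$. The connected group $\mathbf G^\circ$ centralizes the finite normal subgroup $\mathbf K/\mathbf H$. So the pair is generic, contrary to hypothesis.

Thus $\mathbf K^\circ/\mathbf H$ is a nontrivial connected normal subgroup of the nilpotent group $\mathbf N/\mathbf H$, and it meets the centre in positive dimension. Put $\mathbf A=(\mathbf K\cap\mathbf C)^\circ$. By Lemma 3.1, $x([a,a'])=0$ on $\mathbf A\times\mathbf A$. Replace $\mathbf A/\mathbf H$ by its last nonzero subgroup of the form $p^i(\mathbf A/\mathbf H)$. This is a vector group, so Lemma 3.3 applies. ∎

## 4. The generic case

In this section $(\mathbf H,x)$ is generic and $V=N/H$.

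A cocharacter $\lambda$ gives a decomposition $V=V^-\oplus V^0\oplus V^+$. Since $[N^\pm,N^0N^\pm]\subset H^\pm\subset\ker\chi$, two of these pieces are $\beta$-orthogonal unless their signs are opposite (with $0$ opposite to itself). In particular, the radical of $\beta|_{V^0}$ is the radical of $\beta$. Since $\mathbf N^0$ is the unipotent radical of $\mathbf L_\lambda^\circ$, the pair $(\mathbf H^0,x|_{\mathbf H^0})$ is generic in $\mathbf L_\lambda$.

The next lemma is our form of the deep level Bruhat decomposition and the commutator argument of [Yu, §3].

**Lemma 4.1.** *For $s\in\Sigma$ put $K_s=N\cap U_{-\mu}\cap U_{-{}^s\lambda}$.*

(a) *$G=\bigcup_{s\in\Sigma}HP_\mu K_s\,s\,P_\lambda$.*

(b) *If $z\in K_s\smallsetminus H$, there is $\xi\in N\cap U_\mu\cap U_{{}^s\lambda}$ with $\beta(\xi,z)\ne1$.*

(c) *If $g\notin HU_\mu\Sigma U_\lambda$, then $e_\mu ge_\lambda$ acts as zero on every representation of $G$ over $\chi$.*

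*Proof.* The commuting cocharacters $\mu$ and ${}^s\lambda$ cut $V$ into nine pieces $V^{\epsilon\delta}$, with $\epsilon,\delta\in\{-,0,+\}$. By (G2), each is the image of the corresponding subgroup of $N$. Hence
$$N=H(N\cap P_\mu)K_s(N\cap P_{{}^s\lambda}),$$
and (a) follows from Lemma 2.2(a).

In (b), the image of $z$ is a nonzero element of $V^{--}$, so it is not in the radical. It is orthogonal to every piece other than $V^{++}$. So it pairs nontrivially with $V^{++}$.

For such $z$ and $\xi$, on representations over $\chi$ we have
$$e_\mu\, z\,e_{{}^s\lambda}=e_\mu\,\xi z\xi^{-1}e_{{}^s\lambda}=\beta(\xi,z)\,e_\mu\, z\,e_{{}^s\lambda}.$$
So this operator is zero, and (c) follows from (a). ∎

We can now adapt the argument of Howlett and Lehrer [HL].

**Proposition 4.2.** *Let $\pi$ be a representation of $G$ over $\chi$. If $\mathbf L_\lambda=\mathbf L_{\lambda'}$, then $e_{\lambda'}:e_\lambda\pi\to e_{\lambda'}\pi$ is bijective. In particular, $r_\lambda\pi=e_\lambda\pi$.*

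*Proof.* By symmetry it suffices to prove injectivity. We may assume that $\mathbf G$ is connected. We use induction on the dimension of $\mathbf L=\mathbf L_\lambda$, for all groups and generic pairs at once.

Let $\mathbf Z$ be the maximal split central torus of $\mathbf L$. Its nonzero weights on $\operatorname{Lie}\mathbf G$ define hyperplanes in $X_*(\mathbf Z)\otimes\mathbb Q$. The cocharacters with centralizer $\mathbf L$ are those lying in the open chambers, and $\mathbf U_\lambda$ depends only on the chamber of $\lambda$.

*Step 1: reduction to one hyperplane.* Let $\nu$ be a rational point between $\lambda$ and $\lambda'$. A weight that is positive on $\nu$ but not on $\lambda$ is positive on $\lambda'$. So (G1) gives $U_\nu=(U_\nu\cap U_{\lambda'})(U_\nu\cap U_\lambda)$, whence
$$e_{\lambda'}e_\nu e_\lambda=e_{\lambda'}e_\lambda.$$
Moving $\lambda$ and $\lambda'$ inside their chambers, we may assume that the segment between them crosses one hyperplane at a time. It therefore suffices to treat adjacent chambers.

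Let $\nu$ now be the crossing point. By (2), $e_\lambda=e_\lambda^{L_\nu}e_\nu$ and $e_{\lambda'}=e^{L_\nu}_{-\lambda}e_\nu$. Replacing $(\mathbf G,\pi)$ by $(\mathbf L_\nu,e_\nu\pi)$, we may assume that there are just two chambers and that $\lambda'=-\lambda$.

*Step 2.* Let $v\in e_\lambda\pi$ satisfy $e_{-\lambda}v=0$. If $\kappa$ is a non-central cocharacter of $\mathbf L$, then $e^L_\kappa v$ lies in $e_{\lambda*\kappa}\pi$ and is killed by $e_{-(\lambda*\kappa)}$, by (2). By induction $e_\kappa^Lv=0$. Hence $e_\kappa v=0$.

Suppose $u\in U_{-\lambda}$ and $e_\lambda uv\neq0$. By Lemma 4.1(c) with $\mu=\lambda$, we have $u\in HU_\lambda sU_\lambda$, where $\kappa={}^{s^{-1}}\lambda$ is a cocharacter of $\mathbf L$. Then $e_\lambda uv$ is a scalar multiple of $se_\kappa v$. By the previous paragraph, $\kappa\in X_*(\mathbf Z)$.

The centralizer of $\kappa$ contains $\mathbf L$ and is conjugate to it, so $\kappa$ lies in one of the two chambers. Since $e_{-\lambda}v=0$, it lies in the chamber of $\lambda$. Thus $s$ normalizes the parabolic subgroup $\mathbf{NP}_\lambda$, and so belongs to it. Then $\kappa$ and $\lambda$ agree modulo $\mathbf{NU}_\lambda$, which forces $\kappa=\lambda$ and $s\in L$. Therefore $u\in U_{-\lambda}\cap HP_\lambda=H^-$.

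Since $H^-$ acts trivially on $\pi$, we conclude that
$$0=e_\lambda e_{-\lambda}v=\frac{|H^-|}{|U_{-\lambda}|}\,v.\qquad∎$$

**Proposition 4.3.** *Formula (1) holds when $\sigma$ and $\tau$ lie over $\chi$.*

*Proof.* Extend $\sigma$ to a representation $\tilde\sigma$ of $HP_\lambda$, with $H$ acting by $\chi$ and $U_\lambda$ acting trivially. Define $\tilde\tau$ likewise. By Lemma 2.1(b), Proposition 4.2 and adjunction,
$$i_\lambda\sigma\cong\operatorname{Ind}_{HP_\lambda}^G\tilde\sigma,\qquad i_\mu\tau\cong\operatorname{Ind}_{HP_\mu}^G\tilde\tau.$$
Mackey's theorem for finite groups expresses their scalar product as a sum over $HP_\mu\backslash G/HP_\lambda$. By Lemma 4.1(a), each double coset contains an element $g=zs$ with $s\in\Sigma$ and $z\in K_s$.

If $z\notin H$, take $\xi$ as in Lemma 4.1(b). It acts trivially on $\tilde\tau$, while $g^{-1}\xi g\in HU_\lambda$ acts on $\tilde\sigma$ by the scalar $\chi([z^{-1},\xi])\neq1$. So this double coset contributes zero.

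By Lemma 2.2, the double cosets that meet $\Sigma$ are indexed by $M\backslash\Sigma/L$. To compute the term of $s$, conjugate so that $s=1$. Applying (G2) first to $(\mathbf G,\lambda)$ and then to $(\mathbf P_\lambda,\mu)$ gives $HP_\mu\cap HP_\lambda=H(P_\mu\cap P_\lambda)$. The group $P_\mu\cap P_\lambda$ is generated by $L\cap M$, $L\cap U_\mu$, $M\cap U_\lambda$ and $U_\lambda\cap U_\mu$. So the term is
$$\langle e^L_\mu\sigma,\,e^M_\lambda\tau\rangle_{L\cap M}.$$
By Proposition 4.2 for $\mathbf L$ and for $\mathbf M$, this equals $\langle r^L_\mu\sigma,r^M_\lambda\tau\rangle_{L\cap M}$. ∎

## 5. Proofs of Theorem A and its corollaries

### Proof of Theorem A

We prove (1) for every $\mathbf G$, every pair $(\mathbf H,x)$, and all $\sigma,\tau$ over $\chi$, by induction on $\dim\mathbf G/\mathbf H$. The case $\mathbf H=1$ is the theorem. By Proposition 4.3 we may assume that the pair is not generic. Take $\mathbf A$ as in Proposition 3.4.

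Let $Y$ be the set of extensions of $x$ in $(\mathbf A^\vee)^F$. By (M1) and (M2), $y\mapsto\chi_y$ is a $G$-equivariant bijection from $Y$ onto the set of linear characters of $A$ extending $\chi$. In particular, $G_y$ is the stabilizer of $\chi_y$. Each $(\mathbf A,y)$ is a pair in $\mathbf G_y$, and the induction hypothesis applies to it.

Let $Y^\lambda$ be the set of $y\in Y$ such that $\lambda$ lies in $\mathbf G_y$. For any $y\in Y$, the restriction of $y$ to $\mathbf A^\pm$ comes from the commutative group $\mathbf A^\pm/\mathbf H^\pm$. So by Lemma 3.2(b) and (M2),
$$y\in Y^\lambda\iff\chi_y\text{ is trivial on }A^+\text{ and }A^-.$$
This has two consequences.

- Since $A/H=A^-/H^-\times A^0/H^0\times A^+/H^+$, restriction identifies $Y^\lambda$ with the set of linear characters of $A^0$ extending $\chi|_{H^0}$. This identification is $L$-equivariant.
- If $\lambda$ and $\mu$ commute, then $Y^{\lambda*\mu}\subset Y^\lambda$, and hence $Y^{\lambda*\mu}=Y^\lambda\cap Y^\mu$.

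A representation of $L$ over $\chi$ therefore decomposes under $A^0$ as $\sigma=\bigoplus_{y\in Y^\lambda}\sigma_y$. We use the same notation for $G$, $M$ and $C_g=M\cap{}^gL$.

We may assume that $\sigma$ and $\tau$ are irreducible. Choose $y,y'$ with $\sigma_y\ne0$ and $\tau_{y'}\ne0$, so that $\sigma=\operatorname{Ind}_{L_y}^L\sigma_y$. By Lemma 2.1(b), $A$ acts on $i^{G_y}_\lambda\sigma_y$ by $\chi_y$. Lemma 2.1(a) and adjunction then give
$$i_\lambda^G\sigma\cong\operatorname{Ind}_{G_y}^G i_\lambda^{G_y}\sigma_y,\qquad i_\mu^G\tau\cong\operatorname{Ind}_{G_{y'}}^G i_\mu^{G_{y'}}\tau_{y'}.\tag{3}$$

Now consider the right side of (1). We have $|MgL|=|M||L|/|C_g|$. Apply Clifford theory to $A\cap C_g\lhd C_g$, and Lemma 2.1(a) to ${}^g\mathbf L$ and $\mathbf M$. The right side becomes
$$\frac1{|M||L|}\sum_{g\in\Sigma}\ \sum_{z\in Y^\mu\cap gY^\lambda}\theta(g,z),\tag{4}$$
where
$$\theta(g,z)=|C_g\cap G_z|\cdot\Big\langle r_\mu^{({}^gL)_z}\big({}^g(\sigma_{g^{-1}z})\big),\ r^{M_z}_{{}^g\lambda}\tau_z\Big\rangle_{C_g\cap G_z}.$$
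We have $\theta(mgl,mz)=\theta(g,z)$ for $m\in M$ and $l\in L$. Moreover, $\theta(g,z)=0$ unless $z\in My'$ and $g^{-1}z\in Ly$.

If $y'\notin Gy$, both sides of (1) vanish, by (3) and (4). Otherwise conjugate $(\mu,\tau)$ so that $y'=y$. The group $M\times L$ acts transitively on the possible values of $(z,g^{-1}z)$. So (4) equals
$$\frac1{|M_y||L_y|}\sum_{g\in\Sigma\cap G_y}\theta(g,y).$$
This is the right side of (1) for $(\mathbf G_y,\sigma_y,\tau_y)$. By (3) and Clifford theory, the left sides for $\mathbf G$ and $\mathbf G_y$ also agree. The induction hypothesis finishes the proof. ∎

### Proof of Corollary B

We have $\Sigma=\{g:\mu\text{ lies in }{}^g\mathbf L\}=\{g:{}^g\lambda\text{ lies in }\mathbf M\}$, so $\Sigma$ depends only on $\mathbf L$ and $\mathbf M$.

Suppose $\mathbf L_\lambda=\mathbf L_{\lambda'}\ne\mathbf G$. By noetherian induction, assume the first assertion for all proper closed subgroups. Then (1) gives the same value for all four scalar products between $i_\lambda\sigma$ and $i_{\lambda'}\sigma$. So their difference has norm zero. The assertion for $r_\lambda$ follows by adjunction.

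Given an irreducible $\pi$, choose $\lambda$ with $r_\lambda\pi\neq0$ and $\mathbf L_\lambda$ minimal. By (2), the constituents of $r_\lambda\pi$ are cuspidal.

If $\sigma$ and $\tau$ are cuspidal, the term of $g$ in (1) vanishes unless $\mu$ is central in ${}^g\mathbf L$ and ${}^g\lambda$ is central in $\mathbf M$. In that case ${}^g\mathbf L=\mathbf M$ and the term is $\langle{}^g\sigma,\tau\rangle$. This gives uniqueness. ∎

### Proof of Corollary C

A parahoric subgroup is $\mathcal G(\mathfrak o)$ for a smooth affine $\mathfrak o$-group scheme $\mathcal G$. A maximal split torus whose apartment contains the corresponding facet extends to a split torus $\mathcal S\subset\mathcal G$, and $\mathcal S$ is maximal split in the special fibre. Let $\lambda,\mu$ be cocharacters of $\mathcal S$, and let $W$ be the Weyl group of $\mathcal S$ in $\mathcal G(\mathfrak o)$.

The Greenberg transform of $\mathcal G$ at level $\ell$ is a smooth affine $\mathbb F_q$-group $\mathbf G$ with $G=\mathcal G(\mathfrak o_\ell)$. Teichmüller lifts turn $\mathcal S$ into a maximal split torus of $\mathbf G$. Its Weyl group is $W$, because the normalizer of $\mathcal S$ in $\mathcal G$ is smooth.

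Consider the Greenberg transforms of the three factors of the big cell of $\mathcal G$ attached to $\lambda$. They are respectively expanded, centralized and contracted by $\lambda$. Their product is the preimage of the big cell of the special fibre. By (G1) they therefore equal $\mathbf U_{-\lambda}$, $\mathbf L_\lambda$ and $\mathbf U_\lambda$.

Theorem A and Lemma 2.2 now give, for $\mathcal G(\mathfrak o_\ell)$,
$$r_\mu i_\lambda\sigma\cong\bigoplus_{w\in W_\mu\backslash W/W_\lambda}i^M_{{}^w\lambda}\,r^{{}^wL}_\mu({}^w\sigma),$$
where $W_\lambda$ and $W_\mu$ are the stabilizers of $\lambda$ and $\mu$. The functors commute with inflation [CMO1, Theorem 2.18], so the formula holds for $\mathcal G(\mathfrak o)$.

For $\mathrm{GL}_n$ and two block-diagonal subgroups with two blocks each, this formula is the Hopf axiom. The other PSH axioms are established in [CMO3]. ∎

## 6. Unit groups of finite rings

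For unit groups of rings, the reduction of §3 can be carried out with subrings. In this section $R$ is an $\mathfrak o$-algebra of finite cardinality, with radical $J$.

**Theorem 6.1.** *Every irreducible representation of $R^\times$ has the form $\operatorname{Ind}_{R'^\times}^{R^\times}(\omega\otimes\rho)$. Here $R'$ is an $\mathfrak o$-subalgebra with radical $J'$, the dimension of $\omega$ is a power of $q$, and $\rho$ is an irreducible representation of $(R'/J')^\times$.*

A *triple* $(R,I,\chi)$ consists of a two-sided ideal $I\subset J$ and a linear character $\chi$ of $1+I$ such that
$$\chi(1+rb)=\chi(1+br)\qquad(r\in R,\ b\in I).$$
Such a $\chi$ is $R^\times$-invariant. Let $Z$ be the ideal $\{b\in J:Jb+bJ\subset I\}$. When $ab,ba\in I$, put
$$\langle a,b\rangle_\chi=\chi(1+ab)\,\chi(1+ba)^{-1}.$$
This is a form of the Dennis–Stein symbol.

**Lemma 6.2.** (a) *On $J\times Z$ the symbol is bi-additive, and it is trivial if either argument lies in $I$. For $r\in R$ it satisfies*
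$$\langle ar,b\rangle=\langle a,rb\rangle,\qquad\langle ra,b\rangle=\langle a,br\rangle,\qquad\chi([1+a,1+b])=\langle a,b\rangle.$$

(b) *Let $I'$ be an ideal with $I\subset I'\subset Z$ and $\langle I',I'\rangle_\chi=1$. Let $\psi$ be a linear character of $1+I'$ extending $\chi$. Then $\langle\,,\rangle_\psi$ is bi-additive on $R\times I'$, and its left kernel $R'$ is a subalgebra. Moreover $(R',I',\psi)$ is a triple, and $R'^\times$ is the stabilizer of $\psi$ in $R^\times$.*

*Proof.* Expanding $(1+ab)(1+a'b)$ and $(1+ba)(1+ba')$ gives
$$\langle a,b\rangle\langle a',b\rangle=\langle a+(1+ab)a',\,b\rangle.\tag{5}$$
There is a symmetric identity in the second variable.

(a) Taking $a'\in I$ in (5) shows that $\langle a,b\rangle$ depends only on $a$ modulo $I$. Since $aba'\in I$ for all $a'\in J$, (5) then gives additivity in $a$. Additivity in $b$ is proved in the same way.

The first two identities follow from the defining property of $\chi$, applied to $ba$ and $ab$. For the third, put $c=b(1+a)^{-1}$ and $c'=c(1+c)^{-1}$. Then $c'\equiv b$ modulo $I$, and
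$$[1+a,1+b]=(1+ac')\,(1+c)(1+c'a)^{-1}(1+c)^{-1}.$$

(b) The same argument gives bi-additivity, working modulo $I'$ in the first variable and modulo $I$ in the second. So $R'$ is an additive group containing $I'$ and the image of $\mathfrak o$. For $r,s\in R'$ and $b\in I'$,
$$\psi(1+rsb)=\psi(1+sbr)=\psi(1+brs),$$
so $rs\in R'$. Finally, a unit $u$ fixes $\psi$ exactly when $\psi(1+ub)=\psi(1+bu)$ for all $b\in I'$. ∎

We call the passage from $(R,I,\chi)$ to $(R',I',\psi)$ a *step*. We call a triple *terminal* if $Z=J$ and the symbol is nondegenerate on $J/I$.

*Proof of Theorem 6.1.* Let $\pi$ be an irreducible representation of $R^\times$ on which $1+I$ acts by $\chi$. We start from $I=0$.

Let $K\subset J$ be the left kernel of the symbol on $J\times Z$. It is an ideal by Lemma 6.2(a). If $K\ne I$, then $I'=K\cap Z$ strictly contains $I$, because $J$ is nilpotent. The commutators of $1+I'$ lie in $\ker\chi$, so $\pi$ contains a linear character $\psi$ of $1+I'$. By Lemma 6.2(b) and Clifford theory, $\pi$ is induced from an irreducible representation of $R'^\times$ on which $1+I'$ acts by $\psi$.

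Each such step decreases $|R/I|$, so we may assume $K=I$. Then $J/I$ embeds in the dual of $Z/I$, and the triple is terminal.

Put $H=1+I$, $N=1+J$ and $V=J/I\cong N/H$. Since $\mathfrak pJ\subset J^2\subset I$, the group $V$ is an $\mathbb F_q$-vector space. Fix a nontrivial character $\psi_0$ of $\mathbb F_q$, and define $B(a,b)$ by
$$\langle ta,b\rangle=\psi_0(tB(a,b))\qquad(t\in\mathbb F_q).$$
We have $\langle ta,b\rangle=\langle a,tb\rangle$ and $\langle ta,a\rangle=1$. So $B$ is a nondegenerate alternating $\mathbb F_q$-bilinear form, and $|V|=q^{2e}$ for an integer $e$. Hence $N$ has a unique irreducible representation $\omega$ over $\chi$. It is $R^\times$-stable and has dimension $q^e$.

We claim that $\omega$ extends to $R^\times$. By [Is1, 8.16 and 11.31], it suffices to extend it to the preimage of a Sylow $p$-subgroup of $R^\times/N$. Choose primitive orthogonal idempotents $f_i\in R$ with sum $1$. Such a preimage is $NU$, where $U=1+\bigoplus_{i<j}f_iRf_j$.

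By Lemma 6.2(a), $f_iVf_j$ pairs only with $f_jVf_i$. Choose a maximal isotropic subgroup $X$ of $\bigoplus_if_iVf_i$, and let $Q$ be its preimage in $1+\bigoplus_if_iJf_i$. Extend $\chi|_{H\cap Q}$ to a linear character of $Q$, and inflate it to $Q\ltimes U$.

For $b\in f_iIf_j$ with $i\neq j$, we have $\chi(1+b)=\chi(1+f_ib)=\chi(1+bf_i)=1$. So our character agrees with $\chi$ on $H\cap QU$, and the two glue to a linear character of $HQU$. Inducing it to $NU$ gives a representation over $\chi$ of dimension
$$\Big[V:X\oplus\bigoplus_{i<j}f_iVf_j\Big]=q^e.$$
This representation extends $\omega$, which proves the claim.

By Gallagher's theorem [Is1, 6.17], the irreducible representations of $R^\times$ over $\chi$ are exactly the $\omega\otimes\rho$ with $\rho\in\operatorname{Irr}((R/J)^\times)$. ∎

## 7. Proof of Theorem D

### The shape of the polynomial

Apply §6 to $R=M_n(\mathfrak o_\ell)$ and an irreducible representation $\pi$. We obtain a chain of steps from $(R,0,1)$ to a terminal triple $(R',I',\psi)$. Write
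$$|R/R'|=q^c,\qquad|J'/I'|=q^{2e},\qquad R'/J'=\prod_iM_{m_i}(\mathbb F_{q^{\delta_i}}).$$
The algebra $R'$ acts on $\mathbb F_q^n$ with nilpotent kernel. So each of its simple modules occurs there as a composition factor, and $\sum_i\delta_im_i\le n$.

By Green [Gr], the irreducible degrees of $\mathrm{GL}_m(\mathbb F_Q)$ have the form
$$Q^b\prod_{i\le m}(Q^i-1)\Big/\prod_j\prod_h(Q^{e_jh}-1).$$
Here $\sum_je_j|\nu_j|=m$, the index $h$ runs over the hook lengths of $\nu_j$, and the degree in $Q$ is at most $\binom m2$. Substitute this into $\dim\pi=[R^\times:R'^\times]\,q^e\dim\rho$. We get $\dim\pi=f(q)$ for a rational function $f$ of the stated shape, with
$$\deg f\le D:=c+e+\sum_i\delta_i\binom{m_i}2 .$$

The exponent $a$ is non-negative because $f(q)$ is an integer. A partition $\nu$ has at most $|\nu|/r$ hook lengths divisible by $r$. So the cyclotomic polynomial $\Phi_r$ occurs in the denominator of $f$ at most $\sum_jd_j|\nu_j|/r\le n/r$ times. Hence $f\in\mathbb Z[t]$.

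It remains to prove $D\le\binom n2\ell$. We combine a numerical bound with base change.

### A numerical bound

**Lemma 7.1.** *There is a constant $C(n,\ell)$, independent of $\mathfrak o$, such that every irreducible representation of $\mathrm{GL}_n(\mathfrak o_\ell)$ has dimension at most $C(n,\ell)\,q^{\binom n2\ell}$.*

The use of the functional equation below follows an idea of Lapid [La].

*Proof.* Let $E$ be the fraction field of $\mathfrak o$, with valuation $v$ and uniformizer $\varpi$. Let $K_\ell$ be the principal congruence subgroup of level $\ell$, and put $b=\binom n2\ell$.

A smooth irreducible representation of $\mathrm{GL}_n(\mathfrak o)$ occurs in any irreducible quotient of its compact induction to $\mathrm{GL}_n(E)$. So it suffices to bound $\dim\Pi^{K_\ell}$ for irreducible smooth representations $\Pi$ of $\mathrm{GL}_n(E)$.

Such a $\Pi$ is a subquotient of a representation induced from a supercuspidal $\bigotimes\Pi_i$ along a standard parabolic subgroup $P$. The $K_\ell$-fixed space of the induced representation has dimension
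$$[\mathrm{GL}_n(\mathfrak o_\ell):P(\mathfrak o_\ell)]\prod_i\dim\Pi_i^{K_\ell}.$$
The index is at most $n!\,q^{\ell\dim\mathrm{GL}_n/P}$. So we may assume that $\Pi$ is supercuspidal and $n\ge2$.

Take Whittaker models for an additive character of conductor $\mathfrak o$. Let $U$ be the upper unitriangular subgroup of $\mathrm{GL}_{n-1}$. For $\mathcal W$ in the model of $\Pi$, put $\varphi(g)=\mathcal W(\operatorname{diag}(g,1))$. Also put $\widetilde{\mathcal W}(g)=\mathcal W(w_0\,{}^tg^{-1})$, where $w_0$ is the longest permutation matrix. We use three classical results.

1. The map $\mathcal W\mapsto\varphi$ is injective, and $\varphi$ has compact support modulo $U(E)$ [GK].

2. Let $\mathcal W'$ lie in the Whittaker model, for the inverse character, of an irreducible generic representation $\tau$ of $\mathrm{GL}_{n-1}(E)$. Put
$$\Psi(s,\mathcal W,\mathcal W')=\int_{U(E)\backslash\mathrm{GL}_{n-1}(E)}\varphi(g)\mathcal W'(g)|\det g|^{s-1/2}\,dg.$$
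Then $\Psi(1-s,\widetilde{\mathcal W},\widetilde{\mathcal W}')=\gamma\,q^{-\alpha s}\,\Psi(s,\mathcal W,\mathcal W')$ with a constant $\gamma\ne0$. This is [JPS2, Theorem 2.7], since the $L$-factors equal $1$. The integer $\alpha$ is the conductor of $\Pi\times\tau$, and $\alpha\geq0$ (see [BHK]).

3. A smooth Whittaker function on $\mathrm{GL}_{n-1}(E)$ with compact support modulo $U(E)$ is zero if its integral against every such $\mathcal W'$ is zero ([JPS1, Lemme 3.5], [JS, Lemma 3.2]).

Let $\mathcal W$ be fixed by $K_\ell$. Write $g=u\operatorname{diag}(\varpi^{a_1},\dots,\varpi^{a_{n-1}})\kappa$ with $u\in U(E)$ and $\kappa\in\mathrm{GL}_{n-1}(\mathfrak o)$, and put $a_n=0$. If $\varphi(g)\neq0$, invariance under the simple root subgroups of $K_\ell$ forces $a_i-a_{i+1}\ge-\ell$. So $a_i\ge-(n-i)\ell$, and $v(\det g)\ge-b$.

The same holds for $\widetilde{\mathcal W}$. By (2) of the list, the coefficient of $q^{-js}$ in $\Psi(s,\mathcal W,\mathcal W')$ therefore vanishes for $j>b$. By (3) of the list, $\varphi$ vanishes where $v(\det g)>b$.

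So $(a_i)$ ranges over a finite set depending only on $n$ and $\ell$. For each $(a_i)$, the function $\varphi$ is determined by its values at representatives $\kappa$ of $U(\mathfrak o_\ell)\backslash\mathrm{GL}_{n-1}(\mathfrak o_\ell)$. This set has at most $q^b$ elements. ∎

### Base change

For an ideal $I$ contained in the radical of a ring $R$, the group $K_1(R,I)$ is the quotient of $1+I$ by the elements $(1+rb)(1+br)^{-1}$, with $r\in R$ and $b\in I$ [Sw, Theorem 2.1]. The corresponding elements for matrices $r,b$ are also trivial in $K_1(R,I)$. So a triple $(R,I,\chi)$ gives a triple $(M_m(R),M_m(I),\chi^{(m)})$.

The character $\chi^{(m)}$ is trivial on unitriangular matrices, and on diagonal matrices it is the product of the values of $\chi$. These properties determine it. In particular, in a step, $\psi^{(m)}$ extends $\chi^{(m)}$. Bi-additivity and evaluation on matrices with a single nonzero entry give
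$$\langle a,b\rangle^{(m)}=\prod_{i,j}\langle a_{ij},b_{ji}\rangle.\tag{6}$$
This applies first to the pairing of Lemma 6.2(a). It shows that $M_m(I')$ is isotropic, so it then applies also to the pairing of Lemma 6.2(b).

Let $\tilde{\mathfrak o}$ be the unramified extension of $\mathfrak o$ of degree $m$. Embed $R\otimes\tilde{\mathfrak o}$ in $M_m(R)$ by the regular representation, and restrict $\chi^{(m)}$. This gives a triple over $\tilde{\mathfrak o}$ whose radical is $J\otimes\tilde{\mathfrak o}$. By (6),
$$\langle a\otimes t,\,b\otimes t'\rangle=\langle a,\operatorname{Tr}(tt')\,b\rangle .$$
The trace form of $\tilde{\mathfrak o}/\mathfrak o$ is perfect, so the kernels of both pairings commute with $\otimes\,\tilde{\mathfrak o}$. Base change therefore takes steps to steps and terminal triples to terminal triples.

Apply this to the chain attached to $\pi$. At its end, take $\rho$ to be the Steinberg representation, of dimension $q^{m\sum_i\delta_i\binom{m_i}2}$. By Clifford theory along the chain, $\omega\otimes\rho$ induces to an irreducible representation of $\mathrm{GL}_n(\tilde{\mathfrak o}_\ell)$. Since $|\mathrm{GL}_n(\tilde{\mathfrak o}_\ell)|\ge2^{-n}|M_n(\tilde{\mathfrak o}_\ell)|$, its dimension is at least $2^{-n}q^{mD}$. Lemma 7.1 gives
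$$2^{-n}q^{mD}\le C(n,\ell)\,q^{m\binom n2\ell}\qquad\text{for all }m\geq1.$$
Hence $D\le\binom n2\ell$, and Theorem D is proved. ∎
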